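\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hypothesis}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{ex}[thm]{Example}

\def\O{{\mathcal O}}
\def\I{{\mathcal I}}
\def\L{{\mathcal L}}
\def\N{{\mathcal N}}
\def\E{{\mathcal E}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Ql{{\mathbb Q}_\ell}
\DeclareMathOperator{\NS}{NS}

\title{Picard numbers of threefolds in $\mathbb P^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth subvariety of codimension two in $\P^n$ has Picard number one if $n \geq 6$, while the Picard numbers of smooth surfaces in $\P^4$ are unbounded. We settle the remaining case $n=5$ in positive characteristic: every positive integer is the Picard number of a smooth threefold in $\P^5$. The proof rests on a Bertini theorem for linkage inside the preimage of a given threefold, which we apply to a perturbation of the Frobenius map. As an application, every smooth projective fivefold in positive characteristic contains smooth threefolds with ample normal bundle and arbitrarily large Picard number.
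\end{abstract}

\maketitle

\section{Introduction}

Subvarieties of small codimension inherit much of their cohomology from projective space. If $Y \subset \P^n$ is smooth of dimension $d$, the theorems of Barth and Larsen \cite{B,La} say that $H^i(\P^n) \to H^i(Y)$ is bijective for $i \leq 2d-n$, and this remains true for $\ell$-adic cohomology in positive characteristic \cite{Ly}. One would like to know how large the first group outside of this range can be. For surfaces in $\P^4$ this is the classical problem of bounding the irregularity (see \cite[\S 5]{NR}). For threefolds in $\P^5$ it asks whether the Betti number $b_2(Y)$, or at least the Picard number $\rho(Y)$, is bounded.

Many smooth threefolds in $\P^5$ have been constructed, see the survey \cite{DP}. The largest value of $b_2$ that we know of in the literature is $23$, attained by the scroll of degree nine over a K3 surface in Ottaviani's classification \cite{O}. We show that there is no bound in positive characteristic, and that there are no gaps.

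\begin{thm}\label{main1}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $r \geq 1$. Then there are smooth threefolds $Y \subset \P^5_k$ with
\[
\rho(Y) = b_2(Y) = r.
\]
They may be taken to be defined over finite fields, with ample canonical bundle and arbitrarily large degree.
\end{thm}

The usual sources of smooth subvarieties of codimension two are degeneracy loci of maps of vector bundles \cite{Kl} and linkage. The smoothing theorem of Peskine and Szpiro \cite[Proposition 4.1]{PS} includes the following statement.

\begin{thm}\label{PSthm}
Let $X \subset \P^5$ be a smooth threefold. If $m \gg 0$, then two general hypersurfaces of degree $m$ containing $X$ link it to a smooth threefold.
\end{thm}

The complete intersection in Theorem \ref{PSthm} is the preimage of a linear space under an endomorphism of $\P^5$. We replace the linear space with an arbitrary smooth threefold $Y$, so that the residual threefold acquires all divisor classes of $Y$ along with a new one. To state the result, let $X,Y \subset \P^5$ be smooth threefolds over an algebraically closed field of any characteristic and let $\phi: X \to Y$ be a morphism given by forms $\phi_0, \dots, \phi_5$ of degree $m$. For $g_0, \dots, g_5 \in H^0(\I_X(m))$ set
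\[
f = (\phi_0+g_0: \dots : \phi_5+g_5).
\]

\begin{thm}\label{main2}
Suppose that $\I_X(m-1)$ is globally generated.
\begin{enumerate}
\item[(a)] For general $g_i$, the map $f: \P^5 \to \P^5$ is a finite morphism and $f^{-1}(Y) = X \cup Y'$, where $Y'$ is a smooth threefold.
\item[(b)] The $g_i$ can be chosen so that in addition
\[
\rho(Y') = \rho(Y)+1 \quad \text{and} \quad b_2(Y') = b_2(Y)+1.
\]
\end{enumerate}
\end{thm}

When $Y$ is linear, part (a) gives back Theorem \ref{PSthm}. Two devices in the proof are known from other settings. Fakhruddin \cite{F} extends polarized endomorphisms to an ambient projective space by choosing suitable lifts of their coordinates. We also realize a preimage as a linear section of a $\mathbb G_m$-bundle over a product, as in Deligne's approach to the connectedness theorem \cite{FL}.

\subsection{Applications in positive characteristic}
Theorem \ref{main2} calls for a map $\phi$ whose coordinates have larger degree than the equations of $X$. In characteristic $p$ the powers of Frobenius supply such a map onto every $Y$, so the construction can be repeated indefinitely and Theorem \ref{main1} follows. Frobenius has been used in a different way to produce examples in codimension two by Mohan Kumar \cite{MK}, who constructed rank two bundles on $\P^4$. Our threefolds can also be transplanted to other ambient spaces.

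\begin{cor}\label{fivefold}
Every smooth projective fivefold over an algebraically closed field of positive characteristic contains smooth connected threefolds with ample normal bundle and arbitrarily large Picard number.
\end{cor}

In characteristic zero Theorem \ref{main2} applies to the Segre threefold (Example \ref{segre}), but we see no way to continue from there. Thus the following is not answered here.

\begin{ques}
Are the Picard numbers of smooth threefolds in $\P^5_{\mathbb C}$ bounded?
\end{ques}

Section 2 computes the cohomology in low degrees of a general preimage of $Y$ in a quasi-projective fivefold. Section 3 describes $f^{-1}(Y)$ along $X$ and contains the proof of Theorem \ref{main2}. Theorem \ref{main1} and Corollary \ref{fivefold} are deduced in Section 4, which ends with some examples.

\section{Preimages as linear sections}

We identify the preimage of a threefold $Y \subset \P^5$ under a sufficiently variable map $U \to \P^5$ with a linear section of a smooth ninefold. A Lefschetz theorem then gives its cohomology in degrees at most two (Proposition \ref{cohomology}). We do not assume that $U$ is complete, because the main case is $U = \P^5 - X$.

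Throughout, $k$ is algebraically closed and $\ell$ is a prime invertible in $k$. We write $H^i(S)$ for the \'etale cohomology of $S$ with coefficients in $\Ql$, omitting Tate twists, and refer to \cite{Mi} for purity, the Gysin sequence and the K\"unneth formula. If $S$ is smooth and projective, the Kummer sequence shows that $\NS(S) \otimes \Ql \to H^2(S)$ is injective, so $\rho(S)$ is the dimension of the subspace spanned by divisor classes. A smooth closed subscheme of $\P^5$ of pure dimension three is irreducible, since any two components would meet.

\begin{hypothesis}\label{setup}
Let $Y \subset \P^5$ be a smooth threefold with hyperplane class $h \in H^2(Y)$. Let $U$ be a smooth irreducible fivefold, $\L$ a line bundle on $U$ with $c_1(\L) \neq 0$ in $H^2(U)$, and $\phi_0, \dots, \phi_5 \in H^0(\L)$. Let $V \subset H^0(\L)$ be a finite dimensional subspace which generates $\L$ and embeds $U$ as a locally closed subvariety of projective space.
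\end{hypothesis}

For $g = (g_0, \dots, g_5) \in V^6$ put $f_i = \phi_i + g_i$. Let $E$ be the total space of $\L^{\oplus 6}$ and let $y_0, \dots, y_5$ be the tautological sections of the pullback of $\L$ to $E$. They define a smooth morphism from the complement of the zero section to $\P^5$, and we let $T$ be the preimage of $Y$. The projection
\[
\pi: T \to U \times Y
\]
identifies $T$ with the complement of the zero section in the line bundle $\L \boxtimes \O_Y(-1)$. In particular $T$ is smooth and irreducible of dimension $9$.

\begin{lem}\label{section}
With Hypothesis \ref{setup}, there is a locally closed embedding $E \subset \P^N$ and an open embedding $g \mapsto \Lambda_g$ of $V^6$ in the Grassmannian of linear subspaces of codimension $6$ with the following properties. For general $g$, the $f_i$ define a morphism $f: U \to \P^5$, the scheme $f^{-1}(Y)$ is smooth of pure dimension three, and $\pi$ maps $T \cap \Lambda_g$ isomorphically onto the graph of $f: f^{-1}(Y) \to Y$.
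\end{lem}

\begin{proof}
Set $s_i = y_i - \phi_i$. The $s_i$ together with a basis of $V$ have no common zero on $E$, so they define a morphism $E \to \P^N$, where $\P^N$ has $k^6 \oplus V$ as its space of linear forms. For $v \in V$, let $U_v \subset U$ be the open set where $v \neq 0$. The preimage of the affine chart $v \neq 0$ of $\P^N$ is $E|_{U_v}$, which the functions $s_i/v$ identify with $U_v \times \A^6$. Here our morphism is the product of the embedding of $U_v$ given by $V$ with the identity of $\A^6$. Hence $E \to \P^N$ is a locally closed embedding.

Define $\Lambda_g$ by the equations $s_i = g_i$ for $0 \leq i \leq 5$. The spans of these equations are exactly the complements to $V$ in $k^6 \oplus V$, so the $\Lambda_g$ fill out a standard affine chart of the Grassmannian. On $E$ the equations read $y_i = f_i$, so $E \cap \Lambda_g$ is the image of the section $(f_0, \dots, f_5): U \to E$.

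The zero section of $E$ has dimension five and therefore misses a general $\Lambda_g$. For such $g$ the $f_i$ have no common zero, and the section $(f_0, \dots, f_5)$ identifies the scheme $f^{-1}(Y)$ with $T \cap \Lambda_g$. This is smooth of pure dimension three for general $g$ by Bertini's theorem for linear sections, which is valid in every characteristic.
\end{proof}

We will use Deligne's weak Lefschetz theorem for a general hyperplane. The statement below is the case of the perverse sheaf $\Ql[d]$ in \cite[Corollary A.5]{K}; see also \cite[Theorem 3.6]{WZ}.

\begin{thm}\label{deligne}
Let $S \subset \P^N$ be a smooth locally closed subscheme of pure dimension $d$. There is a dense open set of hyperplanes $B$ for which $H^i(S) \to H^i(S \cap B)$ is bijective for $i < d-1$ and injective for $i = d-1$.
\end{thm}

\begin{prop}\label{cohomology}
With Hypothesis \ref{setup}, every dense open set $\Omega \subset V^6$ contains a point $g$ as in Lemma \ref{section} for which restriction to the graph
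\[
H^i(U \times Y) \to H^i(f^{-1}(Y))
\]
is bijective for $i=0,1$ and is surjective for $i=2$, with kernel spanned by $c = c_1(\L) \otimes 1 - 1 \otimes h$.
\end{prop}

\begin{proof}
Shrink $\Omega$ so that the conclusions of Lemma \ref{section} hold on it. The sequences of hyperplanes $(B_1, \dots, B_6)$ whose intersection is $\Lambda_g$ for some $g \in \Omega$ form a dense open set $\Omega' \subset (\check{\P}^N)^6$. We choose the $B_j$ one at a time. If $(B_1, \dots, B_{j-1})$ extends to a point of $\Omega'$, then so does $(B_1, \dots, B_j)$ for general $B_j$. Thus we may also require at each step that $T \cap B_1 \cap \dots \cap B_j$ be smooth of pure dimension $9-j$ and that $B_j$ satisfy Theorem \ref{deligne} for $T \cap B_1 \cap \dots \cap B_{j-1}$. We arrive at $g \in \Omega$ for which
\[
H^i(T) \to H^i(T \cap \Lambda_g) = H^i(f^{-1}(Y))
\]
is bijective for $i \leq 2$.

It remains to prove the assertions for $\pi^*: H^i(U \times Y) \to H^i(T)$. This is clear for $i=0$. The line bundle $\L \boxtimes \O_Y(-1)$ has first Chern class $c$, so its Gysin sequence is
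\begin{multline*}
0 \to H^1(U \times Y) \to H^1(T) \to H^0(U \times Y) \stackrel{c}{\to} H^2(U \times Y) \\
\to H^2(T) \to H^1(U \times Y) \stackrel{c}{\to} H^3(U \times Y).
\end{multline*}
We need both maps labelled $c$ to be injective. The first is injective because $h \neq 0$. For the second, write a class in $H^1(U \times Y)$ as $\alpha \otimes 1 + 1 \otimes \alpha'$. Its product with $c$ has the K\"unneth components
\[
- \alpha \otimes h \in H^1(U) \otimes H^2(Y) \quad \text{and} \quad c_1(\L) \otimes \alpha' \in H^2(U) \otimes H^1(Y),
\]
which both vanish only if $\alpha = 0$ and $\alpha' = 0$.
\end{proof}

\section{Linkage inside a preimage}

We now prescribe $f$ on a threefold $X$, which makes $X$ a fixed component of $f^{-1}(Y)$. Section 2 describes the residual component away from $X$, while along $X$ it is governed by a map between two normal bundles. Theorems \ref{smooth} and \ref{picard} give parts (a) and (b) of Theorem \ref{main2}.

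\begin{hypothesis}\label{setup2}
Let $X, Y \subset \P^5$ be smooth threefolds with normal bundles $\N_X, \N_Y$. Let $\phi_0, \dots, \phi_5$ be forms of degree $m$ which have no common zero on $X$ and define a morphism $\phi: X \to Y$. Assume that $\I_X(m-1)$ is globally generated, and set $U = \P^5 - X$ and $V = H^0(\I_X(m))$.
\end{hypothesis}

\begin{lem}\label{complement}
With Hypothesis \ref{setup2}, we have $H^1(U) = 0$ and $H^2(U)$ is one dimensional, spanned by $c_1(\O_U(1))$. Hypothesis \ref{setup} holds with $\L = \O_U(m)$.
\end{lem}

\begin{proof}
Since $X$ is smooth of codimension two, purity shows that $H^i(\P^5) \to H^i(U)$ is bijective for $i \leq 2$. This gives the first statement and shows that $c_1(\L) \neq 0$. If $G \in H^0(\I_X(m-1))$, then $V$ contains $x_0G, \dots, x_5G$. The open sets $x_iG \neq 0$ cover $U$, and on such a set the ratios $x_jG/x_iG$ are the standard affine coordinates. Therefore $V$ generates $\L$ and embeds $U$.
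\end{proof}

For $g \in V^6$ the forms $f_i = \phi_i + g_i$ define a morphism $f$ on a neighborhood of $X$ with $f|_X = \phi$. Its differential induces a map
\[
\beta_g: \N_X \to \phi^* \N_Y,
\]
which we view as a section of the rank four bundle $\E = \N_X^\vee \otimes \phi^* \N_Y$. Let $D_g \subset X$ be the zero scheme of $\det \beta_g$.

\begin{lem}\label{degeneracy}
With Hypothesis \ref{setup2}, let $g \in V^6$ be general. Then $D_g$ is a smooth connected ample divisor on $X$ and $\beta_g$ has rank one at each of its points.
\end{lem}

\begin{proof}
The Euler sequence gives a surjection $\O_Y(1)^{\oplus 6} \to \N_Y$, under which $(a_0, \dots, a_5)$ acts on a form $G$ vanishing on $Y$ by $G \mapsto \sum a_i \, \partial G/\partial x_i$. Pulling back by $\phi$ and tensoring with $\N_X^\vee$, we obtain a surjection
\begin{equation}\label{euler}
\N_X^\vee(m)^{\oplus 6} \to \E.
\end{equation}
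For such a form $G$, Taylor expansion gives
\[
G(f_0, \dots, f_5) \equiv G(\phi_0, \dots, \phi_5) + \sum_{i=0}^5 g_i \frac{\partial G}{\partial x_i}(\phi_0, \dots, \phi_5) \pmod{\I_X^2}.
\]
Thus $\beta_g - \beta_0$ is the image under (\ref{euler}) of the class of $g$ in $H^0(\N_X^\vee(m))^6$.

Fix $x \in X$ with maximal ideal $\mathfrak m_x \subset \O_{X,x}$. The space $H^0(\I_X(m-1))$ generates $\N_X^\vee(m-1)$ and linear forms surject onto $\O_X(1) \otimes \O_{X,x}/\mathfrak m_x^2$. Taking products, we see that $V$ surjects onto $\N_X^\vee(m) \otimes \O_{X,x}/\mathfrak m_x^2$. It follows that $g \mapsto \beta_g$ induces a surjective affine linear map
\begin{equation}\label{jets}
V^6 \to \E \otimes \O_{X,x}/\mathfrak m_x^2.
\end{equation}

Choose frames for the two bundles and parameters $t_1,t_2,t_3$ on $X$ at $x$. An element of the target of (\ref{jets}) has the form $A = A_0 + t_1A_1 + t_2A_2 + t_3A_3$, where the $A_j$ are $2 \times 2$ matrices over $k$, and
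\[
\det A \equiv \det A_0 + \sum_{j=1}^3 t_j \operatorname{tr}(\operatorname{adj}(A_0) A_j) \pmod{\mathfrak m_x^2}.
\]
This vanishes in two cases. Either $A_0 = 0$, which imposes four conditions, or $A_0$ has rank one and the three traces are zero. In the second case $\operatorname{adj}(A_0) \neq 0$, so there is one condition on each of $A_0, \dots, A_3$. Hence the $g$ for which $\det \beta_g$ vanishes modulo $\mathfrak m_x^2$ form a set of codimension four in $V^6$.

Since $\dim X = 3$, the closed set of all such pairs $(x,g)$ has dimension less than $\dim V^6$. A general $g$ lies outside of its projection, so $\det \beta_g$ has nonzero differential at each of its zeros and $\beta_g$ vanishes nowhere.

Finally, (\ref{euler}) shows that $\E(-1)$ is globally generated. Therefore $\det \E \cong \O_X(2D_g)$ is ample, and $D_g$ is nonempty and connected.
\end{proof}

\begin{thm}\label{smooth}
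With Hypothesis \ref{setup2}, let $g \in V^6$ be general. Then $f: \P^5 \to \P^5$ is a finite morphism and the scheme $Z = f^{-1}(Y)$ is the reduced union of $X$ and a smooth threefold $Y'$. The scheme $X \cap Y'$ is the smooth connected surface $D = D_g$, and $f: Y' \to Y$ is finite and surjective.
\end{thm}

\begin{proof}
The $f_i$ have no common zero on $X$, where they agree with the $\phi_i$. By Lemmas \ref{section} and \ref{complement}, they have no common zero on $U$ and $Z \cap U$ is smooth of pure dimension three. Thus $f$ is a morphism, and it is finite because $f^* \O(1) = \O(m)$ is ample. Let $Y'$ be the closure of $Z \cap U$.

Now let $x \in X$. Choose generators $u_1,u_2$ for the ideal of $X$ in $\O_{\P^5,x}$ and let $z_1,z_2$ be the pullbacks of two generators for the ideal of $Y$ at $\phi(x)$. Then $z_1,z_2$ generate the ideal of $Z$, and since $X \subset Z$ we can write
\[
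\begin{bmatrix} z_1 \\ z_2 \end{bmatrix} = A \begin{bmatrix} u_1 \\ u_2 \end{bmatrix}
\]
for a matrix $A$ over $\O_{\P^5,x}$ whose restriction to $X$ represents $\beta_g$. If $x \notin D$, then $A$ is invertible and $Z = X$ near $x$.

If $x \in D$, then some entry of $A$ is a unit by Lemma \ref{degeneracy}. After changing the generators of both ideals by invertible matrices, we may assume that $A$ is diagonal with entries $1,b$. The restriction of $b$ to $X$ is an equation for the smooth divisor $D$, so $u_1,u_2,b$ belong to a regular system of parameters of $\O_{\P^5,x}$. The ideal of $Z$ is
\begin{equation}\label{local}
(u_1, bu_2) = (u_1,u_2) \cap (u_1,b).
\end{equation}
Hence $Y'$ has ideal $(u_1,b)$ and is smooth of dimension three at $x$, and $X \cap Y'$ has the ideal $(u_1,u_2,b)$ of $D$. Since $Y'$ is a threefold, its image under the finite map $f$ is all of $Y$.
\end{proof}

The surface $D$ accounts for exactly one new class on $Y'$.

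\begin{thm}\label{picard}
With Hypothesis \ref{setup2}, there is $g \in V^6$ as in Theorem \ref{smooth} for which
\[
H^2(Y) \oplus \Ql \to H^2(Y'), \qquad (\alpha,a) \mapsto f^*\alpha + a[D]
\]
is an isomorphism. For this $g$ we have $b_2(Y') = b_2(Y)+1$ and $\rho(Y') = \rho(Y)+1$.
\end{thm}

\begin{proof}
Apply Proposition \ref{cohomology} to the dense open set of $g$ given by Theorem \ref{smooth}. The preimage of $Y$ in $U$ is $Y'-D$. By Lemma \ref{complement} and the K\"unneth formula,
\[
H^1(U \times Y) = H^1(Y) \quad \text{and} \quad H^2(U \times Y) = \Ql \, c \oplus H^2(Y).
\]
Therefore $f^*: H^i(Y) \to H^i(Y'-D)$ is bijective for $i = 1,2$. Consider the Gysin sequence of the smooth divisor $D \subset Y'$:
\[
H^1(Y') \to H^1(Y'-D) \to H^0(D) \to H^2(Y') \to H^2(Y'-D).
\]
Because $f$ is defined on all of $Y'$, the two bijections factor through $H^i(Y')$. Thus the first arrow is surjective and the last arrow is a surjection split by $f^*$. As $D$ is connected, $H^0(D) = \Ql$, and its generator maps to $[D]$. This proves the isomorphism and the formula for $b_2$.

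The isomorphism sends $(\NS(Y) \otimes \Ql) \oplus \Ql$ into $\NS(Y') \otimes \Ql$. Conversely, suppose that $\gamma = f^*\alpha + a[D]$ is the class of a divisor. If $e$ is the degree of $f: Y' \to Y$, the projection formula gives $e \alpha = f_* \gamma - a f_*[D]$, so $\alpha \in \NS(Y) \otimes \Ql$. Hence $\rho(Y') = \rho(Y)+1$.
\end{proof}

\begin{prop}\label{invariants}
In Theorem \ref{smooth} we have $\deg Y' = m^2 \deg Y - \deg X$. If $m \geq 7$, then $K_{Y'}$ is ample.
\end{prop}

\begin{proof}
The map $f$ is flat, so $Z$ has degree $m^2 \deg Y$ and normal bundle $f^* \N_Y$. Write $H$ for the hyperplane class on $Y$ or $Y'$. The local form (\ref{local}) shows that $\omega_Z|_{Y'} \cong \omega_{Y'}(D)$, so adjunction gives
\begin{align*}
K_{Y'} & = f^*(K_Y + 6H) - 6H - D \\
& = f^*(K_Y+4H) + (mH-D) + (m-6)H.
\end{align*}
The divisor $K_Y + 4H$ is nef by Mori's cone theorem, which holds for smooth projective varieties in any characteristic \cite{Mo}. The line bundle $\O_{Y'}(mH-D)$ is a quotient of $\I_X(m)$, hence globally generated. Thus $K_{Y'}$ is ample for $m \geq 7$.
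\end{proof}

\section{Applications to Picard numbers}

In positive characteristic every smooth threefold in $\P^5$ can serve as $Y$ in Hypothesis \ref{setup2}. We use this to prove Theorem \ref{main1} and Corollary \ref{fivefold}, and then work out the first steps of the construction.

\begin{thm}\label{frobenius}
Assume that $k$ has characteristic $p>0$ and let $Y \subset \P^5$ be a smooth threefold. Let $q$ be a power of $p$ such that $\I_Y(q-1)$ is globally generated. Then there is a smooth threefold $Y' \subset \P^5$ of degree $(q^2-1)\deg Y$, finite over $Y$, with $\rho(Y') = \rho(Y)+1$ and $b_2(Y') = b_2(Y)+1$. If $q \geq 7$, then $K_{Y'}$ is ample.
\end{thm}

\begin{proof}
For a form $G$, let $\tilde G$ be the form obtained by taking the $q$th root of each coefficient. Then $G \mapsto \tilde G$ is a graded ring automorphism of $k[x_0, \dots, x_5]$ which is semilinear over $k$. It carries the ideal of $Y$ to the ideal of a smooth threefold $X$ of the same degree for which $\I_X(q-1)$ is globally generated. The identity
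\[
G(x_0^q, \dots, x_5^q) = \tilde G(x_0, \dots, x_5)^q
\]
shows that the forms $\phi_i = x_i^q$ define a morphism $X \to Y$. Thus Hypothesis \ref{setup2} holds with $m=q$, and we apply Theorems \ref{smooth} and \ref{picard} and Proposition \ref{invariants}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Neither $\rho$ nor $b_2$ changes under an extension of algebraically closed fields, so we may take $k = \overline{\mathbb F}_p$. Every threefold is then defined over a finite field. For $r=1$, take a smooth complete intersection of two hypersurfaces of large degree, which has $\rho = b_2 = 1$ by the weak Lefschetz theorem. If $Y$ has $\rho(Y) = b_2(Y) = r$, then Theorem \ref{frobenius} applies for all large $q$ and yields the required threefolds for $r+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fivefold}]
Let $U$ be the fivefold and choose $Y \subset \P^5$ with $\rho(Y) = r$. Hypothesis \ref{setup} holds with $\L$ very ample, $V = H^0(\L)$ and all $\phi_i = 0$. Proposition \ref{cohomology} gives a morphism $f: U \to \P^5$ for which $Z = f^{-1}(Y)$ is a smooth connected threefold and $H^2(U \times Y) \to H^2(Z)$ has one dimensional kernel. Restricting divisor classes from the two factors, we obtain
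\[
\rho(Z) \geq \rho(U) + r - 1.
\]
The map $f$ is finite and flat because $\L$ is ample and $U$ is smooth. The normal bundle of $Z$ is therefore $f^* \N_Y$, which is ample as a quotient of $\L^{\oplus 6}|_Z$.
\end{proof}

\begin{rmk}\label{elementary}
The independence of $D$ from the classes on $Y$, which is all that unboundedness requires, can also be seen numerically. Suppose that $Y$ has degree $d$ and is defined over $\mathbb F_q$, so that $X=Y$ in Theorem \ref{frobenius}, and write $c_i = c_i(\N_Y)$. Then $c_i(\phi^*\N_Y) = q^i c_i$ and $D$ has class $(q-1)c_1$ on $X$. By (\ref{local}), the normal bundle of $D$ in $Y'$ is the kernel of $\beta_g|_D$. Its first Chern class pushes forward to $-c_2(\phi^*\N_Y - \N_X)$ on $X$. Since $c_2 = dH^2$, we find on $Y'$ that
\[
D^2 \cdot H = (q-1)\,(c_1^2 \cdot H) - (q^2-1)\,d^2,
\]
which is negative for large $q$. If $D$ were numerically equivalent to $f^*L$ for a $\mathbb Q$-divisor $L$ on $Y$, then $L$ would be a positive multiple of the ample class $f_*D = q^2(q-1)c_1$. This would make $D$ ample on $Y'$, a contradiction.
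\end{rmk}

\begin{ex}\label{linear}
In any characteristic, let $Y$ be the linear space $x_4=x_5=0$ and let $X$ be an arbitrary smooth threefold. For $m \gg 0$, take $\phi_4 = \phi_5 = 0$ and let $\phi_0, \dots, \phi_3$ be forms of degree $m$ with no common zero on $X$. Then $f^{-1}(Y)$ is the complete intersection $g_4=g_5=0$, so Theorem \ref{smooth} becomes Theorem \ref{PSthm}. The link given by Theorem \ref{picard} has $\rho = b_2 = 2$, however large the Picard number of $X$ may be. This explains why we link inside a scheme which is not a complete intersection.
\end{ex}

\begin{ex}\label{segre}
Let $Y = \P^1 \times \P^2 \subset \P^5$ be the Segre threefold, whose ideal is generated by the three minors of a $2 \times 3$ matrix of variables. Raising the entries of a rank one matrix to the $m$th power gives another matrix of rank one. Thus Hypothesis \ref{setup2} holds in every characteristic with $X=Y$, $\phi_i = x_i^m$ and $m \geq 3$. We obtain smooth threefolds $Y' \subset \P^5$ of degree $3(m^2-1)$ with $\rho(Y') = b_2(Y') = 3$, the first having degree $24$. For $m \geq 7$ they are of general type, so in characteristic zero they have no endomorphism of degree greater than one with which to repeat this step. In characteristic $p$, Theorem \ref{frobenius} continues the sequence with threefolds of degree $3(m^2-1)(q^2-1)$ and Picard number four.
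\end{ex}

\end{document}
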